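# Deterministic Document Exchange with $O(k\log n)$ Bits in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alice has a string $x$ of length $n$, and Bob has a string within edit distance $k$ of it. Orlitsky showed in 1991 that one deterministic message of $O(k\log n)$ bits lets Bob recover $x$, and asked whether this can be done efficiently. Since 2018 the best deterministic polynomial-time bound has been $O(k\log^2(n/k))$. We achieve $O(k\log n)$, in polynomial time with an exponent independent of $k$. This is optimal for $k\le n^{1-\Omega(1)}$, and for every $k$ over alphabets of size $n^{\Theta(1)}$. We also improve the rate of explicit binary codes for a fixed fraction $\varepsilon$ of edits from $1-O(\varepsilon\log^2\frac1\varepsilon)$ to $1-O(\varepsilon\log^{3/2}\frac1\varepsilon)$. One step resembles Rudra and Uurtamo's use of fingerprints for tolerant testing of Reed–Solomon codes.

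## 1. Introduction

The edit distance $\mathrm{ed}(x,y)$ is the least number of insertions, deletions and substitutions that turn $x$ into $y$. In *document exchange*, Alice has $x\in\Sigma^n$, Bob has $y$ with $\mathrm{ed}(x,y)\le k$, and both know $n$ and $k$. Alice sends one message, and Bob must output $x$.

The strings at Hamming distance $k$ from a fixed $y$ need different messages. So at least $\log\big(\binom nk(|\Sigma|-1)^k\big)$ bits are necessary.

### Previous results

Orlitsky [Or] gave a deterministic protocol with $O(k\log n)$ bits and running time exponential in $k$. He left open whether it can be matched efficiently. The main polynomial-time results for binary strings are these.

| Protocol | Bits | Type |
|---|---|---|
| Irmak, Mihaylov, Suel [IMS] | $O(k\log\frac nk\log n)$ | randomized |
| Belazzougui, Zhang [BZ] | $O(k\log^2k+k\log n)$, for $k$ up to a small power of $n$ | randomized |
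| Haeupler [Ha] | $O(k\log\frac nk)$ | randomized |
| Belazzougui [Be] | $O(k^2+k\log^2n)$ | deterministic |
| Cheng, Jin, Li, Wu [CJLW]; Haeupler [Ha] | $O(k\log^2\frac nk)$ | deterministic |
| **This paper** | $O(k\log n)$ | **deterministic** |

The randomized protocols require $y$ to be independent of their coins. For fixed $k$, a message of $4k\log n+o(\log n)$ bits is achievable in time $n^{O(k)}$ [SGB].

There are also efficient edit codes with redundancy $O(k\log n)$ [CJLW] and, for fixed $k$, $2k\log n+O_k(1)$ [GSY]. Their encoders select favourable strings, so they do not give document exchange for an arbitrary $x$.

### New results

**Theorem 1.** Let $|\Sigma|\le n^{O(1)}$. For all $1\le k\le n$ there is a deterministic document exchange protocol with $O(k\log n)$ bits in which both parties run in time $n^{O(1)}$. The implied constants do not depend on $k$.

For any constant $\alpha>0$, this matches the lower bound whenever $k\le n^{1-\alpha}$ or $|\Sigma|\ge n^\alpha$. Part of the proof also improves the bound at the other end of the range.

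**Theorem 2.** Fix $0<\varepsilon<1/2$, let $n$ be sufficiently large, and let $k=\lceil\varepsilon n\rceil$. There is a deterministic document exchange protocol for binary strings with $O(k\log^{3/2}\frac1\varepsilon)$ bits and running time $n^{O_\varepsilon(1)}$. The constant in the message length is absolute.

**Corollary 3.** There are systematic binary codes, with deterministic polynomial-time encoding and decoding, that

1. correct $k$ edits with redundancy $O(k\log n)$, for every $k\le n$;
2. correct any fixed, sufficiently small fraction $\varepsilon$ of edits with rate $1-O(\varepsilon\log^{3/2}\frac1\varepsilon)$.

The previous bounds were $O(k\log^2\frac nk)$ and $1-O(\varepsilon\log^2\frac1\varepsilon)$ [CJLW, Ha]. To my knowledge, the latter was the best known even for non-systematic codes.

For binary strings with $k=n^{1-o(1)}$ we do not reach the optimum $\Theta(k\log\frac nk)$. In Theorem 2, unlike in [CJLW, Ha], the exponent of the running time depends on $\varepsilon$.

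### Ideas and credit

The protocols of [CJLW, Ha] halve a block length $\log\frac nk$ times and pay $k\log\frac nk$ bits each time. We pay $k\log n$ bits only a constant number of times. Two ingredients make this possible.

**Tolerant tests (Section 3).** Rudra and Uurtamo [RU] test closeness to a Reed–Solomon code from short random linear fingerprints. They reduce tolerant testing to error detection on punctured codes, and the punctured positions may be chosen after the fingerprints are computed.

We use similar tests, built from syndromes of hashed pieces, to compare a part of $x$ with a guess that Bob makes later. Our test with tolerance $t$ uses symbols of about $(\log n)/t$ bits. Decoding one test then supplies the data for the next, and the costs form a geometric series. One payment of $O(k\log n)$ bits refines a partition by a polylogarithmic factor.

**A common dictionary (Sections 4–6).** The parties agree exactly on a dictionary of frequent factors of $x$, at all length scales at once. This is affordable because an edit changes only $O(1)$ dictionary entries on average, summed over all scales. Cutting $x$ at its infrequent factors leaves segments that consist of polylogarithmically many easily described pieces.

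Several other ideas come from earlier work:

- Sending syndromes of block hashes is from [IMS].
- Letting Alice choose a small-bias seed, and analysing it through monotone matchings, is from [CJLW, Ha].
- Lemma 7 is a variant of locally consistent parsing [CV, SV, MSU, BGP].
- The successor lists in Section 6 are a form of Schindler's sort transform [Sc].

## 2. Tools

Assume that $n$ is large and put $L=\lceil\log_2n\rceil$. Positions start at $0$, and the *point* $p$ is the gap before position $p$. A *factor* is a contiguous substring $w[p,q)$.

Alice's message consists of parts computed from $x$ alone, which Bob decodes in order. An object is *public* once both parties know it. A string $z$ is *$d$-accurate* for a partition of the positions of $x$ if $|z|=|x|$ and $z$ differs from $x$ on at most $d$ parts.

We use the following standard facts. All their algorithms are deterministic and run in polynomial time.

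**Fact A (syndromes).** A vector of $m\ge2$ symbols of $b$ bits has a *sketch for $d$ errors* of $O(d(b+\log m))$ bits. The vector can be recovered from the sketch and any guess that is wrong in at most $d$ coordinates. The sketch is the syndrome of an interleaved Reed–Solomon code, and it is empty if $d=0$.

For fixed $0<\delta<1/2$, large $m$ and $d\ge\delta m$, the size can be reduced to $O(d(b+\log\frac1\delta))$ by using algebraic-geometry codes over a field of size $\Theta(\delta^{-2})$ [KTV, SkV]. Only Theorem 2 needs this version.

**Fact B (names).** Given $n^{O(1)}$ objects of $n^{O(1)}$ bits each, one can find a prime of $O(L)$ bits modulo which their encodings are distinct. Alice sends the prime. The *name* of any object is then its residue.

**Fact C (small bias [AGHP]).** For every $m$ and $\beta>0$, one can construct in time $(m/\beta)^{O(1)}$ a multiset in $\mathbb F_2^m$ with bias at most $\beta$. A subspace of uniform measure $\rho$ contains at most a $\rho+\beta$ fraction of this multiset.

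**Fact D (alignments).** If $\mathrm{ed}(u,v)\le k$ and $u=u_1\cdots u_m$, then $v=v_1\cdots v_m$ for some words $v_i$ with $\sum_i\mathrm{ed}(u_i,v_i)\le k$.

**Fact E (Fine–Wilf [FW]).** A word with periods $p,q$ and length at least $p+q$ has period $\gcd(p,q)$.

## 3. Refinement by tolerant testing

**Lemma 4 (refinement).** Let $x,y$ have length and alphabet size $n^{O(1)}$, with $\mathrm{ed}(x,y)\le k$. Let $\mathcal P,\mathcal Q$ be public partitions of the positions of $x$ into intervals, where each part of $\mathcal P$ is a union of at most $L^{O(1)}$ parts of $\mathcal Q$. Suppose Bob has a string that is $O(k)$-accurate for $\mathcal P$. Then $O(kL)$ bits from Alice let him compute a string that is $O(k)$-accurate for $\mathcal Q$.

We first describe one round. Its parameters are a power of two $W\ge2$, an integer $h\ge1$ and an integer constant $c\ge10$.

Call the parts of $\mathcal P$ *chunks* and the parts of $\mathcal Q$ *pieces*. In one round each chunk has at most $W$ pieces. After appending empty pieces, write the contents of a chunk as $X=(X_1,\dots,X_W)$. Chunks at different locations are regarded as different.

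A *reading* of $X$ in a string $w$ is a tuple $U=(U_1,\dots,U_W)$ of consecutive, possibly empty, factors of $w$, together with its starting point. Define
$$\mathrm{slack}(U)=\sum_i\big||U_i|-|X_i|\big|,\qquad \mathrm{dist}(U,X)=\#\{i:U_i\ne X_i\}.$$
At most $(2W+1)^s$ readings with a given starting point have slack at most $s$.

### 3.1 The fingerprints

Let $t$ range over $1,2,4,\dots,W$, and put
$$b_t=c\lceil h/t\rceil+c\log_2W.$$
Encode words of length at most $|x|+k$ injectively as bit vectors of one fixed length. For each chunk $X$ and each $i\le W$, Alice will choose a binary matrix $A_{X,i}$ with $b_1$ rows.

For a reading $U$ of $X$, let $g_t(U)\in\mathbb F_{2^{b_t}}^W$ be the vector whose $i$th coordinate is the first $b_t$ bits of $A_{X,i}U_i$. Since $b_{2t}\le b_t$, the vector $g_t(U)$ determines $g_{2t}(U)$.

Let $C_t\subseteq\mathbb F_{2^{b_t}}^W$ be a Reed–Solomon code with $\min(5t,W)$ parity checks. It is the zero code if $5t\ge W$. Distinct codewords differ in more than $5t$ coordinates. Let $\sigma_t(U)$ be the syndrome of $g_t(U)$. It has $O(h+t\log W)$ bits.

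A reading $V$ of $X$ **in $x$** is *deceptive* if one of the following holds:

- $\mathrm{slack}(V)=0$, $\mathrm{dist}(V,X)>0$ and $\sigma_1(V)=\sigma_1(X)$.
- For some $t$, we have $\mathrm{slack}(V)\le2t$ and $\mathrm{dist}(V,X)>3t$, and $g_t(V)-g_t(X)$ is within Hamming distance $2t$ of $C_t$.

A pair $(X,q)$ is *bad* if a deceptive reading of $X$ starts at the point $q$. A *chain* is a sequence of bad pairs whose chunks strictly increase and whose points do not decrease. The matrices are *good* if every chain has at most $k/W$ pairs. This condition does not involve $y$.

**Lemma 5.** For each pair $(X,q)$, the choices of matrices that make it bad are covered by $W^{O(W)}$ subspaces over $\mathbb F_2$ of total measure at most $2^{-ch}$. Each subspace constrains only the matrices of $X$.

*Proof.* Fix $t$, a reading $V$ with $\mathrm{dist}(V,X)>3t$, and a set $E$ of $2t$ coordinates. Consider the event that $g_t(V)-g_t(X)$ agrees with a codeword outside $E$. This is membership in a punctured code, so it is a linear condition on the matrices.

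Choose a set $F$ of $t$ coordinates outside $E$ on which $V$ and $X$ differ. For uniform matrices, the coordinates of $g_t(V)-g_t(X)$ are independent, and those in $F$ are uniform. Since $|E\cup F|=3t$, the coordinates outside $E\cup F$ agree with at most one codeword. So the event has probability at most $2^{-tb_t}\le2^{-ch}W^{-ct}$.

There are at most $(2W+1)^{2t}W^{2t}\le W^{8t}$ choices of $(V,E)$ in which $V$ starts at $q$ and has slack at most $2t$. Summing over $t$ gives at most $2^{-ch}/3$.

At most one reading starting at $q$ has slack $0$. The same argument, with $E=\emptyset$ and $|F|=1$, bounds the probability of the first kind of deception by $2^{-b_1}\le2^{-ch}/2$. ∎

### 3.2 The decoder

**Lemma 6.** Suppose the matrices are good and public, and Bob has a string that is $d$-accurate for $\mathcal P$. Let Alice send, for each $t$, a sketch of the vector $(\sigma_t(X))_X$ for $d_t$ errors, where
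$$d_1=d,\qquad d_t=\lfloor6k/t\rfloor\quad(t\ge2).$$
Then Bob can compute a string that is $25k$-accurate for $\mathcal Q$, in time $n^{O(1)}W^{O(W)}2^{O(h)}$.

*Proof.* A reading $U$ of $X$ in $y$ *passes test $t$* if $\mathrm{slack}(U)\le t$ and $g_t(U)$ is within Hamming distance $t$ of a vector with syndrome $\sigma_t(X)$. That vector is unique. Once Bob knows $\sigma_t(X)$, he can find it by Reed–Solomon decoding. The reading *passes test $0$* if it has slack $0$ and $\sigma_1(U)=\sigma_1(X)$.

A *layout* assigns readings $U_X$ in $y$, each of slack at most $W$, to some of the chunks. Each reading must end no later than the next one starts. The other chunks are *omitted*. Given costs for readings and omissions, a cheapest layout can be found by dynamic programming over the chunk index and the position in $y$.

*Completeness.* Apply Fact D to the pieces of $x$. Each chunk gets a reading $U_X^*$ in $y$ whose piecewise edit distances to $X$ sum to some $e_X^*$, with $\sum_Xe_X^*\le k$. This reading passes every test $t\ge e_X^*$. Omitting the chunks with $e_X^*>W$ gives the *true layout*.

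*Soundness.* Take any layout. Cut $y$ at the ends of all factors in its readings, and apply Fact D. Each reading $U_X$ corresponds to a reading $V_X$ in $x$. Their piecewise edit distances sum to some $e_X$, with $\sum_Xe_X\le k$.

The starting points of the $V_X$ do not decrease, so at most $k/W$ of them are deceptive. Call $X$ *honest* if it has a reading and $V_X$ is not deceptive. We claim:

> (∗) If $X$ is honest, $t\ge1$, $e_X\le t$ and $U_X$ passes test $t$, then $\mathrm{dist}(U_X,X)\le4t$ and the vector found by the test is $g_t(X)$.

Indeed, $V_X$ has slack at most $2t$, and $g_t(V_X)-g_t(X)$ is within distance $2t$ of $C_t$. Honesty gives $\mathrm{dist}(V_X,X)\le3t$, and hence $\mathrm{dist}(U_X,X)\le4t$. The vector found is therefore within distance $5t$ of $g_t(X)$. The two have the same syndrome, so they are equal.

Likewise, if $X$ is honest, $e_X=0$ and $U_X$ passes test $0$, then $\mathrm{dist}(U_X,X)=0$.

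*Recovering all syndromes.* Bob's initial string gives him $\sigma_1(X)$ for all but $d$ chunks, and the first sketch corrects the rest.

Suppose he knows every $\sigma_t(X)$, where $t<W$. He finds a layout that minimizes the number of chunks without a reading that passes test $t$. By comparison with the true layout, this number is at most $k/t$. At most $k/t$ chunks have $e_X>t$, and at most $k/W\le k/t$ have a deceptive $V_X$.

By (∗), Bob obtains the correct $g_t(X)$, and hence the correct $\sigma_{2t}(X)$, for all but $\lfloor3k/t\rfloor=d_{2t}$ chunks. The next sketch corrects the rest.

*The output.* Bob can now run every test. Give a reading the cost $\tau$ equal to the least $t\in\{0,1,2,4,\dots,W\}$ such that it passes all tests from $t$ upward. This is defined, because every reading of slack at most $W$ passes test $W$. Give an omission the cost $\tau=W$.

The true layout costs at most $2k$. Bob takes a cheapest layout and copies its factors into the corresponding pieces whenever the lengths agree. He fills the other pieces arbitrarily.

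An honest chunk has at most $8\max(\tau,e_X)$ wrong pieces. We saw this when the maximum is $0$, and it is trivial when the maximum exceeds $W$. Otherwise, apply (∗) with the least power of two $t\ge\max(\tau,e_X)$.

An omitted chunk has at most $\tau$ wrong pieces. The remaining chunks contain at most $(k/W)\cdot W$ pieces. The total is at most $8(2k+k)+k=25k$. ∎

### 3.3 Proof of Lemma 4

Take $h=L$, and let $W$ be the largest power of two not exceeding $\sqrt L$. Then $W^{O(W)}\le n$.

There are $n^{O(1)}$ pairs $(X,q)$. Choose $c$ large and draw all the matrix entries from a sample space with bias $n^{-c-1}$. By Lemma 5 and Fact C, each pair is bad with probability at most $2n^{-c}$. So some sample point has no bad pair. Alice finds one by exhaustive search and sends its $O(L)$-bit index.

By Fact A, the sketches in Lemma 6 have total size
$$\sum_tO(k/t)\cdot(L+t\log W)=O\big(k(L+\log^2W)\big)=O(kL).$$

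This handles chunks with at most $W$ pieces. In general a chunk has at most $W^R$ pieces for a constant $R$. Group the pieces of each chunk into consecutive sets of $W^i$, for $i=R,\dots,0$, and perform $R$ rounds. ∎

### 3.4 Proof of Theorem 2

Take $h=\lceil\log_2\frac1\varepsilon\rceil$, $R=\lceil\sqrt h\rceil$ and $W=2^R$. For $i=R,\dots,0$, partition $x$ into intervals of length $W^i$, the last possibly shorter. Since $W^R\ge1/\varepsilon$, the first partition has at most $k$ parts. Every string of length $n$ is therefore $25k$-accurate for it.

Apply Lemma 6 with $d=25k$ a total of $R$ times. Bob then has $x$ up to $25k$ wrong bits, and one more sketch corrects them.

Use the second part of Fact A, with vectors padded to length $n$ and $\delta=\varepsilon/W$. Each round costs $O(k(h+\log^2W))=O(kh)$ bits, so the total is $O(kh^{3/2})$.

It remains to find good matrices for each round. We use the dense-subinterval argument of [CJLW]. A chain of more than $k/W$ pairs contains at least $k/(2WL)$ disjoint groups of $L$ consecutive pairs. Along the whole chain, the sum of the chunk index and the point grows by at most $2n$. Within some group it therefore grows by at most $4WL/\varepsilon$. The number of possible such groups is at most
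$$(n+1)^2\binom{\lfloor4WL/\varepsilon\rfloor+2L}{2L}\le2^{c_0hL}$$
for an absolute constant $c_0$.

The pairs in a group involve distinct chunks. By Lemma 5, the event that all of them are bad is covered by $W^{O(WL)}=n^{O_\varepsilon(1)}$ subspaces of total measure at most $2^{-chL}$. With a sufficiently small bias $n^{-O_\varepsilon(1)}$, this event has probability at most $2\cdot2^{-chL}$.

For $c>c_0+1$, some sample point is therefore good. Alice tests each point by computing a longest chain, and sends the index of a good one. The index has $O_\varepsilon(L)$ bits, which is at most $k$ for large $n$. ∎

## 4. Windows

We now turn to Theorem 1. If $k\ge n/2$, Alice sends $x$. So assume $k<n/2$. All strings on a shortest edit path from $x$ to $y$ then have length between $1$ and $2n$.

In this section, a string $w$ has length in that range and is padded on both sides with infinitely many copies of a new letter $\#$. The rules below depend on $n$ and $\Sigma$, and are the same for all $w$.

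### 4.1 A locally consistent parsing

**Lemma 7.** There is an integer $G=O(L)$ with the following property. For every $w$ one can compute, in polynomial time, sets of points $\mathbb Z=S_0\supseteq S_1\supseteq\cdots$ for all $i$ with $2^i\le n^2$. For $i\ge1$ they satisfy $\{0,|w|\}\subseteq S_i\subseteq[0,|w|]$. Call the intervals into which $S_i$ cuts the line *blocks*, and put $\lambda=2^i$. Then:

- (a) Any two adjacent blocks have total length at least $\lambda$.
- (b) Every block longer than $G\lambda$ has a period of at most $\lambda$.
- (c) Whether $p\in S_i$ depends only on the word $w[p-8\lambda,p+8\lambda)$.

*Proof.* Properties (a)–(c) hold for $i=0$. To pass from $S_{i-1}$ to $S_i$, call an interval *short* if its length is less than $\lambda$, and perform two steps.

*Step 1.* Merge every maximal sequence of adjacent short blocks that spell the same word into one *run*, labelled by that word. A block that is not short is a run by itself. Adjacent short runs have different labels. For $i=1$, this step merges the padding into two infinite runs, which never change again.

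*Step 2.* For distinct bit strings $a,a'$ of equal length, let $\phi(a,a')$ encode the first position where they differ, together with the bit of $a$ there. If $a\ne a'$ and $a'\ne a''$, then $\phi(a,a')\ne\phi(a',a'')$.

Consider a maximal sequence of $m$ adjacent short runs. Encode their labels as bit strings $a_1,\dots,a_m$ of a fixed length $n^{O(1)}$. Put
$$a'_r=\phi(a_r,a_{r+1})\quad(r\le m-1),\qquad c_r=\phi(a'_r,a'_{r+1})\quad(r\le m-2).$$
The $a'_r$ have $O(L)$ bits, so the $c_r$ are integers of size $O(L)$. Also $c_r\ne c_{r+1}$.

Keep the point between runs $r$ and $r+1$ exactly when $2\le r\le m-3$ and $c_{r-1}<c_r>c_{r+1}$. Remove the other points inside the sequence.

If the sequence is cut at all, each resulting block contains at least two runs. Each resulting block also contains only $O(L)$ runs, because a stretch of the $c_r$ with no local maximum first decreases and then increases. Let $G$ be this bound.

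For (a), two adjacent short new blocks come from the same sequence of short runs. So each contains at least two old blocks, and has length at least $\lambda/2$ by induction.

For (b), a new block is an unchanged old block, a run with period less than $\lambda$, or a union of at most $G$ short runs.

For (c), Step 1 at a point examines the letters and the points of $S_{i-1}$ within distance $\lambda$. Step 2 examines the results of Step 1 within distance $3\lambda$. By induction, the total radius is at most $\lambda+3\lambda+8(\lambda/2)=8\lambda$. ∎

### 4.2 Windows and their ends

An edit can affect blocks at every scale. We enlarge blocks to windows and choose the ends so that the windows affected by one edit are mostly nested.

Put $D=G+22$, and let $\Delta$ be the least power of two with $\Delta\ge4LD$. Define
$$\lambda_j=\Delta^j,\qquad\mu_j=\lambda_j/L.$$
Let $H\le L$ be least with $\lambda_H\ge n$. For $1\le j\le H$, a *level-$j$ block* is a finite block from Lemma 7 with $\lambda=\lambda_j$. The *head* of such a block $[s,s')$ is $[s,e)$, where $e=\min(s',s+G\lambda_j)$.

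We define windows by induction on the level $j$. Let $R_j(p)$ be the largest level below $j$ of a window whose right end is $p$, or $0$ if there is none. Call $p$ a *right $j$-record* if
$$R_j(p)\ge R_j(p')\quad\text{for all }p'\in[p-\mu_j,p].$$
Define *left $j$-records* symmetrically, using left ends and the range $[p,p+\mu_j]$.

The *window* of a level-$j$ block with head $[s,e)$ is the interval $[l,r)$, where

- $r$ is the first right $j$-record at or after $e+10\lambda_j$;
- $l$ is the last left $j$-record at or before $s-10\lambda_j$.

Every range $[p,p+\lambda_j]$ contains a right $j$-record. To see this, start at $p+\lambda_j$. While the current point is not a record, move left by at most $\mu_j$ to a point with larger $R_j$. There are fewer than $L$ moves. The same holds for left records.

Hence $l\ge s-11\lambda_j$ and $r\le e+11\lambda_j$, which gives
$$20\lambda_j<r-l\le D\lambda_j\le\mu_{j+1}/4.\tag{1}$$
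In particular, windows of higher level are longer. We identify windows that are the same interval.

**Lemma 8.** If a word is spelled by a level-$j$ window of some string, then every occurrence of it in any string is a level-$j$ window.

*Proof.* Use induction on $j$. Let the window be $[l,r)$, with head $[s,e)$. Translate the other string so that the occurrence is also at $[l,r)$.

By Lemma 7(c), the two strings have the same level-$j$ block boundaries in $[s,e]$. The letter at $s$ is not $\#$. So the other string also has a level-$j$ block with head $[s,e)$.

Whether a point of $[e+10\lambda_j,r]$ is a right $j$-record depends only on the lower-level windows that end in $[e+10\lambda_j-\mu_j,r]$. By (1), those windows lie inside $[l,r)$. By induction they are the same in both strings. So the right end is again $r$, and symmetrically the left end is again $l$. ∎

Say that $[l,r)$ *touches* the point $p$ if $l\le p\le r$.

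**Lemma 9.** Let $\mathcal F$ be a set of windows of $w$ that touch a common point. Suppose no member contains a member of lower level. Then $|\mathcal F|=O(1)$.

*Proof.* A level-$j$ window extends at most $11\lambda_j$ beyond its block. So Lemma 7(a) gives:

> (†) Only $O(1)$ level-$j$ windows touch points of a given range of length $\lambda_j$.

Let $I=[l_0,r_0)$ be a member of $\mathcal F$ of least level $i$. By (†), only $O(1)$ members have level $i$. Every other member touches the common point and does not contain $I$, so it has an end in $[l_0,r_0]$.

Members with the same right end are nested. They therefore have the same level, and by (†) there are $O(1)$ of them. The same holds for left ends. So it suffices to show that only $O(1)$ points of $[l_0,r_0]$ are ends of windows of level greater than $i$.

For such a right end $r$, let $m(r)$ be the least level greater than $i$ of a window ending at $r$. We claim that $m(\cdot)$ takes at most one value greater than $i+1$ on $[l_0,r_0]$. Suppose instead that
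$$i+2\le m=m(r)<m'=m(r').$$
The point $r'$ is a right $m'$-record, and $R_{m'}(r')\le i$ by the minimality of $m'$. So no level-$(i+1)$ window ends in $[r'-\mu_{m'},r']$.

The level-$m$ window ending at $r$ comes from a block that starts at some point $s$. By (1),
$$r-\mu_{m'}/4\le s\le r-10\lambda_m.$$
Block boundaries are nested, so $s$ also starts a level-$(i+1)$ block. The window of that block has length at most $\lambda_m$, so it ends in $[s,s+\lambda_m]$. Moreover,
$$|r-r'|\le|I|\le\min(\lambda_m,\mu_{m'}/4).$$
That window therefore ends in $[r'-\mu_{m'},r']$, a contradiction.

Thus $m(\cdot)$ takes at most two values, and by (†) each accounts for $O(1)$ points.

For left ends $l,l'$ the argument is the same. Now $l+10\lambda_m\le s\le l+\mu_{m'}/4$, and the level-$(i+1)$ window starts in $[s-\lambda_m,s]\subseteq[l',l'+\mu_{m'}]$. ∎

A *window word* is a word without $\#$ that is spelled by a window of some string. Its length determines its level. Write $\mathrm{occ}_w(u)$ for the number of occurrences of $u$ in $w$.

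**Corollary 10.** Let $\mathcal A$ be a set of window words in which no member is a factor of a member of higher level. Then
$$\sum_{u\in\mathcal A}|\mathrm{occ}_x(u)-\mathrm{occ}_y(u)|=O(k).$$

*Proof.* A single edit turns $\alpha a\beta$ into $\alpha a'\beta$, where $|a|,|a'|\le1$. Occurrences inside $\alpha$ or inside $\beta$ are common to both strings. In either string, all other occurrences touch the point $|\alpha|$. They are windows by Lemma 8, so there are $O(1)$ of them by Lemma 9. Now sum over the edits. ∎

## 5. Describing a factor whose windows are known

Let $\mathcal E$ be a set of words. A word is *$\mathcal E$-basic* if it is a single letter, or a factor of $vvv\cdots$ for some factor $v$ of a word in $\mathcal E$. It is *$\mathcal E$-simple* if it is a concatenation of at most three $\mathcal E$-basic words.

For a word $X$ of length $N\ge1$, let $\pi(X)$ be the least period of its *middle third* $X[\lfloor N/3\rfloor,\lceil2N/3\rceil)$.

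We define a partition $\mathcal Q(N,\pi)$ of $[0,N)$ that depends only on the two integers $N$ and $\pi$. Put $K=100\Delta D$ and $m=\lfloor N/2\rfloor$. For $I=[p,q)$, put $d(I)=\min(p,N-q)$.

1. Repeatedly halve intervals, starting from $[0,N)$, until each interval $I$ is a singleton or satisfies $|I|\le d(I)/K$.
2. If $\pi\le N/4$, cut $[m,m+\pi)$ into $O(\Delta)$ intervals, each a singleton or of length at most $\pi/\Delta$. Add all their endpoints as cuts.

At each depth of the halving, only $O(K)$ intervals are split. So for $N\le2n$ there are $O(KL)=L^{O(1)}$ pieces. The condition in step 1 survives further cutting.

**Lemma 11.** Let $X=x[a,b)$ with $0\le a<b\le n$. Suppose $\mathcal E$ contains the word of every window $[l,r)$ with $a<l$ and $r<b$. Put $N=|X|$ and $\pi=\pi(X)$. Then $X$ can be computed from $N$, $\pi$, and the list that gives, for each piece of $\mathcal Q(N,\pi)$, its word if that word is $\mathcal E$-simple and $\bot$ otherwise.

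*Proof.* Translate so that $a=0$. We show that if a piece $I$ is not simple, then $\pi\le N/4$, the piece is disjoint from $[m,m+\pi)$, and
$$X[p]=X\big[m+((p-m)\bmod\pi)\big]\quad\text{for all }p\in I.\tag{2}$$
This suffices: the pieces inside $[m,m+\pi)$ are then all simple, and (2) fills in the missing pieces.

A non-simple piece has $|I|\ge2$. Put $d=d(I)$, let $j\ge1$ be least with $\lambda_j\ge|I|$, and write $\lambda=\lambda_j$. Then
$$\lambda<\Delta|I|\le\frac d{100D}.\tag{3}$$
By (1), level-$j$ windows are shorter than $d/100$. So every level-$j$ block that starts in $[d/10,N-d/10]$ has its window word in $\mathcal E$.

By Lemma 7(a), $I$ meets at most three level-$j$ blocks. Let $B=[s,s')$ be one of them. Then $s<N-d$ and $s'>d$. There are three cases.

- **$s\ge d/10$.** The window word of $B$ is in $\mathcal E$ and contains the head of $B$. Either $B$ equals its head, or by Lemma 7(b) the head contains a full period of $B$. So $B$ is basic.
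- **$s<d/10$ and $s'\le N-d/10$.** Here $|B|>0.9d>G\lambda$, so $B$ has a period of at most $\lambda$. The window word of the next block is in $\mathcal E$ and contains the last $\lambda$ letters of $B$. So $B$ is basic.
- **$s<d/10$ and $s'>N-d/10$.** Again $B$ has a period $q\le\lambda$. It contains both $I$ and the middle third of $X$.

Factors of basic words are basic. Since $I$ is not simple, the third case must occur.

In that case $\pi\le q\le\lambda<N/100$. Fact E, applied to the middle third, shows that $\pi$ divides $q$. The block $B$ has period $q$ and contains a factor of length $q$ with period $\pi$, so all of $B$ has period $\pi$. Since $B$ contains $[m,m+\pi)$, equation (2) follows.

Finally, if $I$ lay inside $[m,m+\pi)$, then $|I|\le\pi/\Delta$. By (3) this would give $\lambda<\pi$, a contradiction. ∎

## 6. Proof of Theorem 1

Alice first chooses names that are distinct on the window words occurring in $x$ (Fact B).

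For a set $\mathcal E$ of window words, an $\mathcal E$-simple word has an $O(L)$-bit *code*. For each of its basic parts, the code gives either a letter, or the name of a word in $\mathcal E$ and four integers. The integers are the position and length of $v$, and the offset and length of the factor of $vvv\cdots$.

We always use the lexicographically first code, which exhaustive search finds in polynomial time. A word that is not simple has code $\bot$.

For a window word $u$, let $\mathcal E_u$ be the set of window words that are proper factors of $u$. By Lemma 8, this set can be computed from any string containing $u$. The *description* of $u$ consists of $|u|$, $\pi(u)$, and the $\mathcal E_u$-codes of the pieces of $\mathcal Q(|u|,\pi(u))$.

Descriptions have at most $b_0$ bits, for some $b_0$ with $L\le b_0\le L^{O(1)}$. If $u$ occurs in $x$, Lemma 11 recovers $u$ from its description and the shorter words that the description names.

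Put $M=Lb_0$ and define
$$\mathcal D(w)=\{\text{window words }u:\ \mathrm{occ}_w(u)\ge2M\cdot\mathrm{level}(u)\},\qquad\mathcal D=\mathcal D(x).$$
A factor of $u$ occurs at least as often as $u$. So $u\in\mathcal D$ implies $\mathcal E_u\subseteq\mathcal D$.

### Step 1: Bob learns the dictionary $\mathcal D$

Call a window word *disturbed* if $|\mathrm{occ}_x(u)-\mathrm{occ}_y(u)|\ge M$. Apply Corollary 10 to each level separately. This shows that there are $O(kH/M)=O(k/b_0)$ disturbed words.

Call a level-$j$ window word *fragile* if $|\mathrm{occ}_x(u)-2Mj|<M$. Suppose a level-$j$ word $u$ is a factor of a fragile word $u'$ of level $j'>j$. Then
$$\mathrm{occ}_x(u)\ge\mathrm{occ}_x(u')>2Mj'-M\ge2Mj+M,$$
so $u$ is not fragile. Corollary 10 therefore applies to the fragile words of **all levels together**. Only $O(k)$ of them have different counts in $x$ and $y$.

A word in exactly one of $\mathcal D(x)$ and $\mathcal D(y)$ is either disturbed, or fragile with different counts. Hence
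$$|\mathcal D(x)\mathbin\triangle\mathcal D(y)|=O(k).$$
Alice sends a sketch, for $O(k)$ errors, of the indicator vector of the names of $\mathcal D$. It has $O(kL)$ bits. Bob uses the names of $\mathcal D(y)$ as his guess and recovers the names of $\mathcal D$.

Next consider the vector of descriptions of the words in $\mathcal D$, ordered by name. For each name, Bob picks a window word $u'$ with that name and $\mathrm{occ}_y(u')\ge M$, if there is one, and guesses its description.

Suppose the guess for $u\in\mathcal D$ is missing or wrong. If it is missing, then $\mathrm{occ}_y(u)<M$, so $u$ is disturbed. If it is wrong, then $u'\ne u$. Names are distinct on the window words of $x$, so $u'$ does not occur in $x$ and is disturbed.

In both cases some disturbed word has this name. So only $O(k/b_0)$ guesses fail, and a sketch of $O(k)$ bits corrects them. Bob now reconstructs the words of $\mathcal D$ in order of increasing length.

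### Step 2: Bob learns a sequence of segment labels

The dictionary $\mathcal D$ is now fixed and public. An *anchor* of a string $w$ is an inclusion-minimal window among those that contain no $\#$ and whose word is not in $\mathcal D$.

By Lemma 8, being an anchor depends only on the word spelled. No anchor contains another, so their left ends are distinct and are in the same order as their right ends.

Cut $w$ at the left ends of its anchors into *segments* $X_0,X_1,\dots,X_m$, where $X_0$ may be empty. Let $A_i$ be the word of the anchor at which $X_i$ starts, and let $A_0$ be empty. The pairs $(A_i,X_i)$ are the *tokens* of $w$.

**The token sequences of $x$ and $y$ have edit distance $O(k)$.** Consider one edit, from $\alpha a\beta$ to $\alpha a'\beta$. The anchors inside $\alpha$ come first, those inside $\beta$ come last, and both groups are common to the two strings. All other anchors touch $|\alpha|$, so by Lemma 9 each string has $O(1)$ of them. The only tokens that can change are theirs and that of the last anchor inside $\alpha$ (or token $0$, if there is no such anchor).

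Alice chooses names that are distinct on the tokens of $x$. The *label* of a token $(A,X)$ consists of its name, $|X|$ and $\pi(X)$, with $\pi=1$ for an empty segment. Labels lie in a public set $\Gamma$ of size $n^{O(1)}$.

Let $\xi$ and $\eta$ be the label sequences of $x$ and $y$. Then $\mathrm{ed}(\xi,\eta)=O(k)$. Anchor words are not in $\mathcal D$, so each label occurs at most $T=2ML$ times in $\xi$.

For each $\gamma\in\Gamma$, list in order the labels that immediately follow the occurrences of $\gamma$ in $\xi$. Truncate the list, or pad it with blanks, to length exactly $T$. Concatenate these lists in a fixed order of $\Gamma$ to obtain a string $\Lambda(\xi)$. Define $\Lambda(\eta)$ in the same way.

One edit of a label sequence causes at most three edits in its lists, and at most six after truncation and padding. So $\mathrm{ed}(\Lambda(\xi),\Lambda(\eta))=O(k)$, and the two strings differ in $O(k)$ of the lists.

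Apply Lemma 4 to these two strings. Take $\mathcal P$ to be the partition into lists, $\mathcal Q$ the partition into single symbols, and $\Lambda(\eta)$ as Bob's initial string. This is allowed because $T=L^{O(1)}$. One further sketch for $O(k)$ errors gives Bob $\Lambda(\xi)$ exactly. The cost is $O(kL)$ bits.

Alice also sends the length and the first label of $\xi$. No list of $\xi$ was truncated. So Bob recovers $\xi$ by repeatedly taking the first unused entry in the list of the current label.

### Step 3: Bob learns $x$

The labels give the length and the value of $\pi$ for every segment of $x$. So two partitions of $x$ are now public:

- $\mathcal P$, the partition into segments;
- $\mathcal Q$, obtained by cutting each nonempty segment $X$ according to $\mathcal Q(|X|,\pi(X))$.

Each segment has $L^{O(1)}$ pieces.

Bob computes an optimal alignment of $\xi$ and $\eta$. Whenever it matches two equal labels, he copies the segment of $y$ into the place of the corresponding segment of $x$. Their lengths agree, because labels include lengths. He fills the other $O(k)$ segments arbitrarily.

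Names are distinct on the tokens of $x$. So a copied segment can be wrong only if its token does not occur in $x$ at all. There are $O(k)$ such positions in the token sequence of $y$, and each is used at most once. Bob's string is therefore $O(k)$-accurate for $\mathcal P$.

By Lemma 4, another $O(kL)$ bits give him a string $z$ that is $O(k)$-accurate for $\mathcal Q$.

Finally, Alice sends a sketch, for $O(k)$ errors, of the vector of $\mathcal D$-codes of the pieces of $x$. It has $O(kL)$ bits. A code depends only on the word of the piece and on public data. So Bob's guess computed from $z$ has $O(k)$ errors, and he recovers the vector.

Every window $[l,r)$ strictly inside a segment $[a,b)$ has its word in $\mathcal D$. Otherwise it would contain an anchor with left end in $(a,b)$, and the segment would have been cut there. So Lemma 11 applies to every nonempty segment with $\mathcal E=\mathcal D$, and Bob recovers $x$.

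The protocol uses two applications of Lemma 4, a constant number of further sketches of $O(kL)$ bits, and $O(L)$ other bits. Every step is deterministic and takes time $n^{O(1)}$. ∎

## 7. Proof of Corollary 3

We use the standard reduction, as in [CJLW, Ha]. Let $s(x)$ be Alice's message for $2k$ edits, padded to a fixed length.

Schulman and Zuckerman [SZ] give polynomial-time binary codes of constant rate that correct a constant fraction of edits. Use one to encode $s(x)$ as a word $E$ of length $m=O(|s(x)|+k)$ that tolerates $2k$ edits. The codeword is $xE$.

After at most $k$ edits, the first $n$ received letters are within edit distance $2k$ of $x$, and the last $m$ are within edit distance $2k$ of $E$. The decoder recovers $s(x)$ and then runs Bob's algorithm.

Theorem 1 gives the first claim. For the second, take $k=\lceil2\varepsilon n\rceil$ and apply Theorem 2 with $5\varepsilon$ in place of $\varepsilon$. For small $\varepsilon$ we have $m\le n$, so $k$ is at least an $\varepsilon$ fraction of the codeword length. ∎
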